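# Kazhdan–Lusztig character formulas for the elliptic Hall algebra and quantum toroidal $\mathfrak{gl}_\ell$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $q$-character of every simple module in category $\mathcal O$ of the elliptic Hall algebra. The same formula holds for quantum toroidal $\mathfrak{gl}_\ell$, for affine Yangians of type A, and for all their shifted versions. We assume only that no parameter is a root of unity (for Yangians, that none is zero). The answer involves Kazhdan–Lusztig polynomials of symmetric groups for generic parameters, and of affine symmetric groups otherwise.

## 1. Introduction

Bechtloff Weising [BW] constructs representations of the positive elliptic Hall algebra as large-rank limits of modules over spherical double affine Hecke algebras (DAHAs). That paper asks how these representations relate to geometry and to the other known ones.

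Behind this lies a basic problem. The elliptic Hall algebra is quantum toroidal $\mathfrak{gl}_1$, and the simple modules $L(\psi)$ in its category $\mathcal O$ are classified by rational functions $\psi$ [Mi, FJMM2]. *What are their characters?*

**Previous results.**

* Explicit formulas are known for many modules with simple spectrum: Fock and MacMahon modules and their relatives [FFJMM, FJMM1, BFM], and the modules of [BW]. For generic parameters, Freitas and Mukhin [FM] classify the locally finite modules of this kind over toroidal $\mathfrak{gl}_\ell$.
* Neguţ [Ne1] expresses the weight multiplicities of any $L(\psi)$ as dimensions of quotients of shuffle algebras, and relates simple modules to critical $K$-theory [Ne2]. Neguţ and Wang [NW] compare these dimensions along coverings of quivers. These results do not evaluate them in general.
* Kazhdan–Lusztig type formulas are known for loop algebras of finite type [Na, KTWWY, VV] and for DAHAs of finite rank [Va]. Arakawa [Ar] found the ordinary characters of simple $W$-algebra modules. That result is the counterpart of Theorem A below for the Yangian with $\ell=1$, after all variables $T_\gamma$ are set equal.

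**What is new.** Theorems A and B give every weight multiplicity of every $L(\psi)$ as an explicit finite sum. No integrability, simple spectrum or genericity is assumed. In particular they cover the one-parameter quantum toroidal algebras, and the resonant parameters of the minimal models.

The proof extends the large-rank limit of [BW]. There one row of a Young diagram grows; here all segments of a multisegment grow. We show that every weight space of every $L(\psi)$ is a stable weight space of spherical DAHA modules built from perverse sheaves.

## 2. Statement of the results

### The algebras

Let $\Gamma=\mathbb Z/\ell\times\mathbb C^\times$ in the toroidal case and $\Gamma=\mathbb Z/\ell\times\mathbb C$ in the Yangian case. We write $\Gamma$ multiplicatively. Let $\omega$ be its standard invariant $1$-form, and let $\operatorname{Res}$ denote the sum of the residues at all points of $\Gamma$.

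The parameters are elements $q_1,q_2,q_3\in\Gamma$ with $q_1q_2q_3=1$, whose $\mathbb Z/\ell$-components are $1,0,-1$ in some order. **We assume that each $q_s$ has infinite order.** The elliptic Hall algebra is the case $\Gamma=\mathbb C^\times$.

Write the Drinfeld generators as $e[g]$ and $f[g]$, linear in $g\in\mathbb C[\Gamma]$. Monomials on the $i$-th component of $\Gamma$ give the modes of the $i$-th currents. Let $K(z)$, $z\in\Gamma$, denote the commuting Cartan currents, which are series at the punctures of $\Gamma$. Up to normalization, each of our algebras, shifted or not, has the relations

$$K(z)f[g]=f[A(z,\cdot)\,g]\,K(z),\qquad [e[g'],f[g]]=\operatorname{Res}\,g'gK\omega. \tag{1}$$

Here $A(z,w)=\zeta(w,z)/\zeta(z,w)$, where $\zeta$ is a rational function on $\Gamma^2$ with divisor $\sum_s\{z=q_sw\}-\{z=w\}$. The other relations will play no role.

Let $\psi$ be a rational function on $\Gamma$, nonzero on each component. The simple module $L(\psi)$ over the appropriately shifted algebra is generated by a vector $v_0$ with $e[g]v_0=0$ and $K(z)v_0=\psi(z)v_0$.

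We regard finite multisets in $\Gamma$ as elements of $\mathbb N[\Gamma]\subset\mathbb Z[\Gamma]$, ordered coefficientwise. Put $\partial_s=1-[q_s]$; this is not a zero divisor. For $x\in\mathbb N[\Gamma]$, let $L(\psi)_x$ be the generalized eigenspace of $K(z)$ with eigenvalue $\psi(z)\prod_{\gamma\in x}A(z,\gamma)$. This function has divisor $\operatorname{div}\psi+\partial_1\partial_2\partial_3x$, so it determines $x$. The normalized $q$-character is

$$\chi(\psi)=\sum_x\dim L(\psi)_x\,T^x,\qquad T^x=\prod_{\gamma\in x}T_\gamma .$$

By Lemma 1 below it depends only on $\operatorname{div}\psi$. For $W\in\mathbb N[\Gamma]$, we write $L(W)$ and $\chi(W)$ when $\operatorname{div}\psi=-\partial_3W$. We also define a product of Fock characters,

$$\Phi(W)=\prod_{w\in W}\ \sum_{\lambda}\ \prod_{(i,j)\in\lambda}T_{wq_1^iq_2^j},$$

where $\lambda$ runs over Young diagrams with corner box $(0,0)$.

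### Highest weights as permutations

Choose a homomorphism $h:\Gamma\to\mathbb R$ of abstract groups with all $h(q_s)\ne0$. After changing its sign and renumbering the $q_s$, we assume

$$h(q_1)>0,\qquad h(q_3)>0,\qquad\text{so that}\quad 0<h(q_1)<-h(q_2). \tag{2}$$

Let $\Gamma_0=\langle q_1,q_2\rangle$. In the *generic* case $\Gamma_0\cong\mathbb Z^2$, and any numbering is possible. In the remaining *resonant* case, all relations follow from a single one, $q_1^{d_1}q_2^{d_2}=1$, with $d_1>d_2>0$.

Write $W'\succeq W$ if $W,W'\in\mathbb N[\Gamma]$ and $W-W'=\partial_1\partial_2x$ for some $x\in\mathbb N[\Gamma]$. Denote this $x$ by $x(W,W')$.

Suppose that $W$ has $m$ elements, all in one coset $w_0\Gamma_0$. Pull $W$ back to a multiset in $\mathbb Z^2$ along $(a,b)\mapsto w_0q_1^aq_2^b$. List its first coordinates $a_i$ and its second coordinates $b_i$, each in weakly increasing order.

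* In the generic case $1\le i\le m$. Put $\mathfrak S=S_m$.
* In the resonant case $i\in\mathbb Z$, with $a_{i+m}=a_i+d_1$ and $b_{i+m}=b_i+d_2$. Let $\mathfrak S$ be the affine symmetric group, consisting of the bijections $\sigma$ of $\mathbb Z$ with $\sigma(i+m)=\sigma(i)+m$ and $\sum_{i=1}^m(\sigma(i)-i)=0$.

For $\sigma\in\mathfrak S$ put

$$W_\sigma=\sum_{i=1}^m\big[w_0q_1^{a_i}q_2^{b_{\sigma(i)}}\big].$$

Then $W=W_\sigma$ for some $\sigma$, after shifting the numbering of the $b_i$ in the resonant case. Every $W'\succeq W$ also has this form. Indeed, $W'$ has the same sequences $a,b$, and it has the same value of $\sum_{w}h(w)$, which determines the shift.

The $\sigma$ with $W_\sigma=W'$ form a double coset for the finite parabolic subgroups stabilizing $a$ and $b$. Let $\sigma_{W'}$ be its longest element. Define $P_{W,W'}$ to be the Kazhdan–Lusztig polynomial $P_{\sigma_W,\sigma_{W'}}$ of $\mathfrak S$. If $W$ meets several cosets of $\Gamma_0$, take the product over the cosets.

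### The theorems

**Theorem A.** *For every $W\in\mathbb N[\Gamma]$,*

$$\Phi(W)=\sum_{W'\succeq W}P_{W,W'}(1)\,T^{x(W,W')}\chi(W'). \tag{3}$$

*Consequently $\chi(W)$ is a product over the cosets of $\Gamma_0$. For $W$ in a single coset,*

$$\chi(W)=\sum_{\tau\ge\sigma_W}P^{-}_{\sigma_W,\tau}\,T^{x(W,W_\tau)}\,\Phi(W_\tau), \tag{4}$$

*where $P^-$ is the inverse of the matrix $(P_{\sigma,\tau}(1))_{\sigma,\tau\in\mathfrak S}$.*

Only finitely many terms contribute to each monomial.

**Theorem B.** *Let $\psi$ be arbitrary, with multiset of poles $D^+$ and multiset of zeros $D^-$. Put*

$$W^{(k)}=\sum_{j=0}^{k-1}[q_3^j]D^++\sum_{j=1}^{k}[q_3^{-j}]D^- .$$

*Then $\chi(\psi)=\lim_{k\to\infty}\chi(W^{(k)})$. More precisely, the coefficients of $T^x$ agree whenever $x$ is disjoint from $[q_3^k]D^++[q_3^{-k}]D^-$.*

## 3. Locality and the proof of Theorem B

The residue formula in this section is the usual shuffle pairing. Its use for characters follows [Ne1, NW].

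For $g=g_1(z_1)\cdots g_n(z_n)$ put $f[g]=f[g_n]\cdots f[g_1]$ and $e[g]=e[g_1]\cdots e[g_n]$, and extend linearly to $\mathbb C[\Gamma^n]$. Suppose that some operators satisfy (1), and that $v_0$ is a highest weight vector of weight $\psi$.

Commute $e[g'_n]$ through $f[g]v_0$. The result is a sum over $j$, in which the $j$-th operator $f$ is deleted and $g$ is replaced by

$$\operatorname{Res}_{z_j}\ g'_n(z_j)\,g\,\psi(z_j)\prod_{i<j}A(z_j,z_i)\,\omega(z_j).$$

Iterate, and name the variables so that $z_n$ is deleted first and $z_1$ last. This gives $e[g']f[g]v_0=B(g',g)v_0$, where

$$B(g',g)=\operatorname{Res}_{z_1}\cdots\operatorname{Res}_{z_n}\ g'\,\frac{\operatorname{Sym}\big(g\prod_{i<j}\zeta(z_i,z_j)\big)}{\prod_{i<j}\zeta(z_j,z_i)}\prod_i\psi(z_i)\omega(z_i). \tag{5}$$

Here $\operatorname{Sym}$ is the sum over $S_n$. The numerator is regular, since its simple poles on the diagonals cancel. By simplicity, the degree $n$ part of $L(\psi)$ is the quotient of $\mathbb C[\Gamma^n]$ by the right kernel of $B$.

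Near $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_n)$ use coordinates $z_i=\gamma_i\exp(u_i)$. Then (5) is the sum over $\boldsymbol\gamma$ of the normalized integrals over the tori $|u_i|=\epsilon_i$, for small $\epsilon_1<\dots<\epsilon_n$. To see this, fix $z_1,\dots,z_{j-1}$ on their circles. The poles in $z_j$ then lie within $\epsilon_{j-1}$ of finitely many points, and circles of radius $\epsilon_j$ about those points enclose them.

The integral at $\boldsymbol\gamma$ vanishes unless each $\gamma_j$ is a pole of $\psi$ or equals $q_s\gamma_i$ for some $i<j$. So finitely many $\boldsymbol\gamma$ contribute. Collecting the orderings of each multiset $x$ gives

$$B=\sum_xB_x,$$

where $B_x$ depends only on finite jets of $g$ and $g'$ at the orderings of $x$. Jets at finitely many points can be prescribed independently. Hence this decomposition is unique, and it decomposes $L(\psi)$ as a direct sum.

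For symmetric $s$ we have $B_x(g',sg)=B_x(sg',g)$. Also, $K(z)$ acts by multiplying $g$ by $\psi(z)\prod_iA(z,z_i)$. Therefore

$$\dim L(\psi)_x=\operatorname{rank}B_x. \tag{6}$$

**Lemma 1.** *The number $\dim L(\psi)_x$ depends only on the following data on the finite set $\operatorname{supp}x$: the multiplicities of $x$, the orders $\operatorname{ord}_\gamma\psi$, and the numbers $\#\{s:\gamma'=q_s\gamma\}$.*

*Proof.* Near an ordering of $x$, each $\psi(z_i)$ is a unit times a power of $u_i$, and each $\zeta(z_i,z_j)$ is a unit times a power of $u_i-u_j$. The exponents are determined by the listed data. Absorb the units inside $\operatorname{Sym}$ into $g$, and all other units into $g'$. These operations are invertible on jets, so they preserve the rank of $B_x$. ∎

*Proof of Theorem B.* We have

$$\partial_3W^{(k)}=D^+-D^--[q_3^k]D^++[q_3^{-k}]D^-.$$

Under the stated condition this agrees with $-\operatorname{div}\psi$ on $\operatorname{supp}x$, so Lemma 1 applies. The condition holds for large $k$ because $q_3$ has infinite order. ∎

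The group $\Gamma_0$ is $\mathbb Z^2$ or the product of $\mathbb Z$ with a finite cyclic group, so it embeds in $\mathbb C^\times$. Any finite union of its cosets then embeds equivariantly. By Lemma 1, **it suffices to prove Theorem A for $\Gamma=\mathbb C^\times$**, with $\omega=dz/z$ and

$$A(z,w)=\prod_s\frac{z-q_s^{-1}w}{z-q_sw}.$$

We assume this from now on.

## 4. Modules from perverse sheaves

This section is a spherical version of Vasserot's construction of DAHA modules [Va]; compare [We].

### Lattices

Let $\eta$ be a variable of degree $q_2$. Let $V$ be a $\Gamma$-graded free $\mathbb C[\eta^{\pm1}]$-module of finite rank $r$. Let $G$ be its group of graded automorphisms, and $E$ its space of endomorphisms of degree $q_1$.

Thus $E$ is a representation space of the quiver with vertices $\Gamma/q_2^{\mathbb Z}$ and arrows $c\to q_1c$. The components of this quiver are linear in the generic case, and are cycles of length $d_1\ge2$ in the resonant case.

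A *lattice* is a graded free $\mathbb C[\eta]$-submodule $F\subset V$ of rank $r$. Put $\bar F=F/\eta F$. The *type* of $F$ is the multiset $Y=\operatorname{ch}\bar F=\partial_2\operatorname{ch}F$, where $\operatorname{ch}$ is the graded dimension. The lattices of type $Y$ form a partial flag variety of $G$. The variety

$$X_Y=\{(\xi,F):\ \xi\in E,\ F\text{ of type }Y,\ \xi F\subset F\}$$

is a vector bundle over it, and the projection $\pi_Y:X_Y\to E$ is projective. Its image consists of nilpotent elements, because $h$ is bounded above on the degrees occurring in $F$.

Put $Z_{Y',Y}=X_{Y'}\times_EX_Y$. By the Bruhat decomposition, it is paved by vector bundles over affine spaces, stable under a maximal torus $\mathbb T\subset G$. In particular, its Borel–Moore homology is spanned by algebraic cycles. All homology and Chow groups have complex coefficients.

Stabilizers in $G$ of points of $E$ are connected. So the decomposition theorem gives

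$$\pi_{Y*}\mathbb C=\bigoplus_OM_O(Y)\otimes IC_O. \tag{7}$$

Here $O$ runs over the nilpotent orbits, $M_O(Y)$ is a graded vector space, and $IC_O$ restricts to $\mathbb C$ in degree $0$ on $O$. We use two standard facts [CG, §§8.5–8.6; see also Na, §14].

**(G1)** Convolution acts on $M_O=\bigoplus_YM_O(Y)$, and the map $H_*(Z_{Y',Y})\to\operatorname{Hom}(M_O(Y),M_O(Y'))$ is onto.

**(G2)** For $\xi\in O$, the space $M_O(Y)$ is the quotient of $H_*(\pi_Y^{-1}(\xi))$ by the radical of the intersection form, computed in the preimage of a transversal slice at $\xi$. The quotient map respects convolution and parity. Transposed algebraic classes act by adjoint operators.

### Hecke correspondences

Let $u_1,\dots,u_r$ be the Chern roots of $\bar F$, with $u_i$ belonging to the summand of degree $\gamma_i$. Put $y_i=\gamma_i\exp(u_i)$. This identifies the completion of $H_G^*(X_Y)$ with the completed local ring $\widehat{\mathcal O}_Y$ of $(\mathbb C^\times)^r/S_r$ at $Y$.

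For $\gamma\in Y$ put $Y'=Y-[\gamma]+[q_2\gamma]$. Let $C\subset Z_{Y',Y}$ be the locus where $F'\subset F$, with projections $p:C\to X_Y$ and $p':C\to X_{Y'}$. The quotient $F/F'$ is a line in degree $\gamma$. Put $u=c_1(F/F')$. There are two descriptions of $C$:

* Over $X_Y$, it parametrizes the line quotients of $\bar F_\gamma$ that vanish on $\xi\bar F_{\gamma/q_1}$.
* Over $X_{Y'}$, it parametrizes the lines $\eta F/\eta F'$ in the kernel of $\xi:\bar F'_{q_2\gamma}\to\bar F'_{q_1q_2\gamma}$.

Each description exhibits $C$ as the zero locus of a section of a vector bundle on a projective bundle. The sections are transversal, since every endomorphism of $\bar F$ of degree $q_1$ lifts to $F$, and likewise for $F'$.

Thus $C$ is smooth, and it is a vector bundle over a partial flag variety. The ring $H^*_G(C)$ is generated by $u$ over $p^*H_G^*(X_Y)$. Moreover

$$p_*\varphi=\pm\sum_{i:\gamma_i=\gamma}\varphi|_{u=u_i}\frac{\prod_{j:\gamma_j=\gamma/q_1}(u_i-u_j)}{\prod_{j\ne i,\ \gamma_j=\gamma}(u_i-u_j)}. \tag{8}$$

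The same formula gives $p'_*$, with $\gamma$ and $\gamma/q_1$ replaced by $q_2\gamma$ and $q_1q_2\gamma$. On $C$, the variables $y_i$ of $F'$ are those of $F$, except that $\gamma\exp(u)$ is multiplied by $q_2$.

Put

$$\kappa(z)=\frac{(z-q_1)(z-q_3)}{(z-1)(z-q_2^{-1})}.$$

**Proposition 2.** *There are operators on $M_O$ satisfying (1), with $K(z)=\prod_i\kappa(z/y_i)$. The operators $f[g]$ and $e[g]$ are sums of components $M_O(Y)\to M_O(Y')$ and $M_O(Y')\to M_O(Y)$, given by convolution with*

$$g(\gamma\exp u)\,U\cap[C]\qquad\text{and}\qquad\big(g(\gamma\exp u)\,U'\cap[C]\big)^{\rm t}$$

*respectively. Here $U,U'$ are units in the completion of $H_G^*(C)$, independent of $g$.*

*Proof.* Let $D_i$ be the substitution $y_i\mapsto q_2y_i$, and let $c=(1-q_1)(1-q_3)/(1-q_2^{-1})$. Consider the Macdonald operators of the spherical DAHA,

$$e[g]=c\sum_ig(y_i)\prod_{j\ne i}\frac{y_i-q_1y_j}{y_i-y_j}\,D_i,\qquad f[g]=\sum_ig(y_i/q_2)\prod_{j\ne i}\frac{y_i-q_1^{-1}y_j}{y_i-y_j}\,D_i^{-1}.$$

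They satisfy the first relation in (1), since $\kappa\big(z/(q_2w)\big)=A(z,w)\kappa(z/w)$. In $[e[g'],f[g]]$, the terms $D_iD_j^{-1}$ with $i\ne j$ cancel, because

$$\frac{y_i-q_1y_j}{y_i-y_j}\cdot\frac{y_j-q_1^{-1}q_2y_i}{y_j-q_2y_i}=\frac{y_j-q_1^{-1}y_i}{y_j-y_i}\cdot\frac{q_2y_i-q_1y_j}{q_2y_i-y_j}.$$

What remains is

$$c\sum_i\Big((g'g)(y_i)\prod_{j\ne i}\kappa\Big(\frac{y_i}{y_j}\Big)-(g'g)\Big(\frac{y_i}{q_2}\Big)\prod_{j\ne i}\kappa\Big(\frac{y_i}{q_2y_j}\Big)\Big).$$

This equals $\operatorname{Res}g'gK\omega$, since $\kappa\omega$ has residue $c$ at $1$ and $-c$ at $q_2^{-1}$.

These operators act on $\bigoplus_Y\widehat{\mathcal O}_Y$. The component $\widehat{\mathcal O}_{Y'}\to\widehat{\mathcal O}_Y$ of $e[g]$ consists of the terms with $\gamma_i=\gamma$. The product in such a term differs from the fraction in (8) by a unit, which is symmetric in the other variables of each degree. So this component is $p_*\big(g(\gamma\exp u)U'p'^*(\cdot)\big)$ for a unit $U'$. The formula for $p'_*$ treats $f[g]$ in the same way.

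It remains to show that the relations hold among the convolution classes themselves. For this it suffices that $H_*^G(Z_{Y',Y})$ act faithfully on equivariant cohomology. The quiver has no loops, so $E^{\mathbb T}=0$ and $Z_{Y',Y}^{\mathbb T}=X_{Y'}^{\mathbb T}\times X_Y^{\mathbb T}$ is finite. After localization, the fixed point classes act as nonzero multiples of matrix units. By the paving, $H_*^G\subset H_*^{\mathbb T}$ embeds in the localization. This proves faithfulness.

Faithfulness persists after completion because the action is graded. Now forget equivariance and apply (G1). ∎

## 5. Long segments

Fix $N\in\mathbb R$ and put $H=\{\gamma:h(\gamma)\le N\}$. Call $\gamma$ *deep* if $q_3\gamma\in H$. Deep points lie in $H$. Let $n(\gamma)$ be the least $n\ge0$ with $\gamma q_1^n\notin H$.

For nilpotent $\xi\in E$, define

$$F(\xi)_\gamma=\ker\big(\xi^{n(\gamma)}|_{V_\gamma}\big).$$

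This is the largest graded $\mathbb C[\xi,\eta]$-submodule of $V$ supported in $H$.

To describe it, split $V$ into Jordan blocks $\mathbb C[\xi,\eta^{\pm1}]/(\xi^{n_i})\cdot v_i$ with $v_i$ homogeneous. Let $s_i=\deg\xi^{n_i-1}v_i$. Rescale $v_i$ by a power of $\eta$ so that

$$s_i\in H,\qquad s_i/q_2\notin H. \tag{9}$$

A basis vector $\xi^j\eta^lv_i$ lies in $F(\xi)$ exactly when its last nonzero image under powers of $\xi$ has degree in $H$. This means $l\ge0$. Hence

$$F(\xi)=\bigoplus_i\mathbb C[\xi,\eta]/(\xi^{n_i})\cdot v_i . \tag{10}$$

Now let $W$ be a multiset in $H$. Choose $(V,\xi)$ with one Jordan block for each $w\in W$, of length $n(w)$ and with generator $v_w$ of degree $w$. Condition (9) holds by (2). Let $O=O(W)$ be the orbit of $\xi$, and let $F_0=F(\xi)$. The type $Y_W$ of $F_0$ satisfies

$$\partial_1Y_W=W-R(W),\qquad\text{where}\quad R(W)=\sum_{w\in W}\big[wq_1^{n(w)}\big]. \tag{11}$$

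For $x\in\mathbb Z[\Gamma]$ put $Y=Y_W-\partial_2x$, and write

$$Q_x=\pi_Y^{-1}(\xi),\qquad M_x=M_O(Y).$$

These are empty and zero if there is no lattice of type $Y$. A lattice of type $Y$ has character $\operatorname{ch}F_0-x$. So for $x\ge0$, maximality of $F_0$ gives

$$Q_x=\{\text{graded }\mathbb C[\xi,\eta]\text{-submodules }F\subset F_0\text{ with }\operatorname{ch}(F_0/F)=x\}. \tag{12}$$

**Lemma 3.** *We have $\dim M_0=1$. Every $M_x$ is spanned by the images of algebraic cycles on $Q_x$, and hence is even.*

*Proof.* The fibre $Q_0$ is a point. Suppose that $\xi'\in E$ preserves $F_0$. Then $\xi'^{\,n(w)}v_w=0$, because the degree of this vector is outside $H$. For $\xi'$ in a nonempty open set, the vectors $\xi'^jv_w$ with $j<n(w)$ form a $\mathbb C[\eta]$-basis of $F_0$. Such $\xi'$ lie in $O$.

So $\pi_{Y_W}$ has image $\overline O$ and is bijective over $O$. This gives $\dim M_0=1$. By (G1), $M_x$ is spanned by convolutions of algebraic cycles with the class of the point $Q_0$. These convolutions are algebraic. ∎

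The next lemma is the key step. Its proof adapts an induction of Nakajima [Na, §13]. For the correspondence $C$ that removes a line in degree $\gamma$, define a map of Chow groups

$$\theta_{\gamma,k}:A_*(Q_{x-[\gamma]})\to A_*(Q_x),\qquad\alpha\mapsto p'_*(u^k\cap p^!\alpha).$$

Here $p^!$ is the refined pullback [Fu, Ch. 6]. Under the cycle map, $\theta_{\gamma,k}$ is convolution with $u^k\cap[C]$.

**Lemma 4.** *Let $x\ne0$ be a multiset of deep points. Then $A_*(Q_x)$ is spanned by the images of the $\theta_{\gamma,k}$, for $\gamma\in x$ and $k\ge0$.*

*Proof.* Let $\varepsilon_\gamma(F)$ be the dimension of the common kernel of $\xi$ and $\eta$ on $(V/F)_\gamma$. It is upper semicontinuous. We use three observations.

(a) Let $F\in Q_x$ and $\gamma\in H$. By maximality of $F_0$, this common kernel lies in $F_0/F$. So $\varepsilon_\gamma(F)=0$ unless $\gamma\in x$. Also $\varepsilon_\gamma(F)>0$ for some $\gamma\in x$, since $\xi$ and $\eta$ are commuting nilpotent operators on $F_0/F\neq0$.

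(b) Multiplication by $\eta$ identifies the common kernel in degree $q_3\gamma$ with the kernel of $\xi:\bar F_{\gamma/q_1}\to\bar F_\gamma$. So $p$ is a projective bundle, possibly empty, over the open subset of its target where $\varepsilon_{q_3\gamma}=0$. Its hyperplane class is $u$.

(c) If $F/F'$ is a line in degree $\gamma$, then

$$\varepsilon_\gamma(F')=\varepsilon_\gamma(F)+1,\qquad\varepsilon_{q_3\gamma}(F')=\varepsilon_{q_3\gamma}(F).$$

Indeed, $F$ and $F'$ agree in the degrees $q_1^{\pm1}\gamma$, $q_2^{\pm1}\gamma$ and $q_3\gamma$.

Let $\mathcal N$ be the span in the statement. We claim that for $\gamma\in x$ and $j\ge1$, every cycle supported on $\Sigma'=\{\varepsilon_\gamma\ge j\}\subset Q_x$ has its class in $\mathcal N$. We use descending induction on $h(\gamma)$ and, for fixed $\gamma$, descending induction on $j$. For large $j$ the set $\Sigma'$ is empty.

Put $\Sigma=\{\varepsilon_\gamma\ge j-1\}\subset Q_{x-[\gamma]}$. Consider the open subsets

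$$S=\{\varepsilon_\gamma=j-1,\ \varepsilon_{q_3\gamma}=0\}\subset\Sigma,\qquad S'=\{\varepsilon_\gamma=j,\ \varepsilon_{q_3\gamma}=0\}\subset\Sigma'.$$

By (c), $p^{-1}(\Sigma)=p'^{-1}(\Sigma')$ and $p^{-1}(S)=p'^{-1}(S')$. The map $p':p^{-1}(S)\to S'$ is proper, and it is surjective since $j\ge1$. So it is surjective on Chow groups with complex coefficients.

By (b) and the projective bundle formula, $A_*(S')$ is therefore spanned by the classes $p'_*(u^k\cap p^*\alpha)$ with $\alpha\in A_*(S)$. Extend each $\alpha$ to a class $\bar\alpha$ on $\Sigma$. Then $p'_*(u^k\cap p^!\bar\alpha)$ is a class on $\Sigma'$ that restricts to the given class on $S'$, and its image in $A_*(Q_x)$ lies in $\mathcal N$.

By excision, every cycle on $\Sigma'$ is congruent modulo $\mathcal N$ to a cycle on

$$\{\varepsilon_\gamma\ge j+1\}\cup\{\varepsilon_{q_3\gamma}\ge1\}.$$

The induction on $j$ handles the first set. For the second, $q_3\gamma\in H$ because $\gamma$ is deep. By (a), either this set is empty or $q_3\gamma\in x$. In the latter case $h(q_3\gamma)>h(\gamma)$, so the induction on $h$ applies. This proves the claim.

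By (a), every irreducible subvariety of $Q_x$ lies in $\{\varepsilon_\gamma\ge1\}$ for some $\gamma\in x$. The lemma follows. ∎

**Theorem 5.** *If $x$ is a multiset of deep points, then $\dim L(W)_x=\dim M_x$.*

*Proof.* Let $v_0$ span $M_0$. We first make it a highest weight vector. The components of $e[g]v_0$ lie in finitely many spaces $M_{-[\gamma]}$. If $\gamma\in H$, then $Q_{-[\gamma]}$ is empty by maximality of $F_0$. If $\gamma\notin H$, the component vanishes as soon as $g$ vanishes to high enough order at $\gamma$.

So there is a polynomial $\rho$, with no zeros in $H$, such that $e[\rho g]v_0=0$ for all $g$. Replace $e[g]$ by $e[\rho g]$ and $K$ by $\rho K$. This preserves (1), and it preserves the description in Proposition 2 of the components with $\gamma\in H$.

Now $v_0$ is a highest weight vector of weight $\psi=\rho\prod_{\gamma\in Y_W}\kappa(z/\gamma)$. By (11),

$$-\operatorname{div}\psi=\partial_1\partial_3Y_W-\operatorname{div}\rho=\partial_3W-\partial_3R(W)-\operatorname{div}\rho .$$

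This agrees with $\partial_3W$ on $H$. By Lemma 1, $\dim L(W)_x=\dim L(\psi)_x$.

Consider the maps

$$\mathbb C[\Gamma^n]\to M_x,\quad g\mapsto\operatorname{pr}_xf[g]v_0,\qquad\qquad\mathbb C[\Gamma^n]\to M_x^*,\quad g'\mapsto\operatorname{pr}_0e[g']|_{M_x}, \tag{13}$$

where $n=|x|$ and $\operatorname{pr}_x$ is the projection onto $M_x$. By Proposition 2, both depend only on finite jets at the orderings of $x$. Summed over all multisets of size $n$, their pairings give $B$. By uniqueness of the decomposition of $B$, the pairing of the two maps (13) is $B_x$. In view of (6), it suffices to prove that both maps are onto.

We use induction on $n$, the case $n=0$ being clear. Lemmas 3 and 4 give

$$M_x=\sum_{\gamma\in x,\ k\ge0}\theta_{\gamma,k}M_{x-[\gamma]}. \tag{14}$$

Choose $g\in\mathbb C[\Gamma]$ with $g(\gamma\exp u)=u^l$ to high order, and vanishing to high order at the other relevant points. Then $f[g]$ acts on $M_{x-[\gamma]}$ as $u^lU\cap[C]$, and $e[g]$ acts on $M_x$ as $(u^lU'\cap[C])^{\rm t}$.

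Since $U$ is a unit, in ordinary cohomology we can write $u^k=\sum_lu^lU\,p^*s_l$. The classes $s_l$ act on $M_{x-[\gamma]}$. So (14) shows that $M_x$ is spanned by vectors $f[g]v$ with $v\in M_{x-[\gamma]}$ and $\gamma\in x$. By induction, the first map in (13) is onto.

Suppose that $v\in M_x$ is annihilated by the image of the second map. By induction, $(u^lU'\cap[C])^{\rm t}v=0$ for all $l$ and all $\gamma\in x$. Writing $u^k=\sum_lu^lU'p^*s'_l$ gives $(u^k\cap[C])^{\rm t}v=0$. By (G2), $v$ is orthogonal to the image of every $\theta_{\gamma,k}$. By (14) and nondegeneracy of the form on $M_x$, we get $v=0$. So the second map is onto. ∎

## 6. Proof of Theorem A

Write $IC_{O,O'}(v)=\sum_i\dim\mathcal H^{2i}(IC_{O'})_\xi\,v^i$ for $\xi\in O$; the odd stalks vanish. We use Henderson's refinement of theorems of Zelevinsky and Lusztig. We have reversed the order of the indices, which does not change Kazhdan–Lusztig polynomials.

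**Theorem** [He, Theorems 1.1 and 1.2]. *Let $(\alpha_i)$ and $(\beta_i)$ be weakly increasing sequences of integers. For the linear quiver, index them by $1,\dots,m$. For the cyclic quiver with $d$ vertices, index them by $\mathbb Z$, with $\alpha_{i+m}=\alpha_i+d$ and $\beta_{i+m}=\beta_i+d$. For $\sigma\in\mathfrak S$ with $\alpha_i\le\beta_{\sigma(i)}$ for all $i$, let $O_\sigma$ be the nilpotent orbit with multisegment $\sum_{i=1}^m[\alpha_i,\beta_{\sigma(i)}]$. If two such elements $\sigma,\tau$ are longest in their double cosets for the stabilizers of $\alpha$ and $\beta$, then $IC_{O_\sigma,O_\tau}=P_{\sigma,\tau}$.*

For a coset $w_0\Gamma_0$, let $\beta(b)=\max\{a:w_0q_1^aq_2^b\in H\}$. By (2), $\beta$ is strictly increasing. In the resonant case, $\beta(b+d_2)=\beta(b)+d_1$. If $W_\sigma$ lies in $H$, then $O(W_\sigma)$ has multisegment $\sum_i[a_i,\beta(b_{\sigma(i)})]$. Different cosets give different components of the quiver. Hence, for $W'\succeq W$ with both in $H$,

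$$IC_{O(W),O(W')}=P_{W,W'}. \tag{15}$$

Now fix $W$ and $x\in\mathbb N[\Gamma]$. Choose $N$ so large that all points of $W$ and of $(1+[q_1])(1+[q_2])x$ are deep. Let $\xi\in O=O(W)$ and $Y=Y_W-\partial_2x$. Taking Euler characteristics of the stalks of (7) at $\xi$ gives

$$\operatorname{Eu}(Q_x)=\sum_{O'}IC_{O,O'}(1)\,\operatorname{sdim}M_{O'}(Y), \tag{16}$$

where $\operatorname{sdim}$ is the even dimension minus the odd dimension.

**The left side.** A torus acts on $F_0$ by rescaling $\xi$, $\eta$ and each $v_w$. It acts on the variety (12), and its fixed points are the monomial submodules. They correspond to tuples of Young diagrams, one for each $w\in W$, whose box degrees $wq_1^iq_2^j$ form the multiset $x$. The restriction $i<n(w)$ is automatic, because $x$ lies in $H$. So $\operatorname{Eu}(Q_x)$ is the coefficient of $T^x$ in $\Phi(W)$.

**The orbits that contribute.** Suppose that $O'$ contributes to (16), and let $\xi'\in O'$. Then $O\subset\overline{O'}$, so semicontinuity of kernels gives $\operatorname{ch}F(\xi')\le\operatorname{ch}F_0$. Also $\pi_Y^{-1}(\xi')\neq\emptyset$, so maximality of $F(\xi')$ gives $\operatorname{ch}F(\xi')\ge\operatorname{ch}F_0-x$. Thus

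$$\operatorname{ch}F(\xi')=\operatorname{ch}F_0-x'\qquad\text{with }0\le x'\le x.$$

Write $F(\xi')$ as in (10), and put $W'=\sum_i[\deg v_i]$ and $R'=\sum_i[s_iq_1]$. Applying $\partial_1\partial_2$ gives

$$W'-R'=(W-\partial_1\partial_2x')-R(W).$$

The term in parentheses is supported on deep points. By (9), no point of $R'$ or $R(W)$ is deep. So $R'$ is the sum of $R(W)$ and the non-deep part of $W'$.

On the other hand $|R'|\le|R(W)|$, since $\xi'$ has at most as many Jordan blocks as $\xi$. Therefore $R'=R(W)$ and $W'=W-\partial_1\partial_2x'$. In particular $s_i\in H$ and $s_iq_1\notin H$, so $n_i=n(\deg v_i)$. We have shown that $O'=O(W')$ with $W'\succeq W$ and $x(W,W')\le x$.

**Their contributions.** Conversely, let $W'\succeq W$ with $x'=x(W,W')\le x$. For $\gamma\in H$, the map $\gamma\mapsto\gamma q_1^{n(\gamma)}$ takes the same value at $\gamma$ and $q_1\gamma$. Hence $R(W')=R(W)$. Then (11) gives $Y_{W'}=Y_W-\partial_2x'$.

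So $O(W')$ is an orbit in the same space $E$, and $Y=Y_{W'}-\partial_2(x-x')$. By (10), distinct $W'$ give distinct orbits. Lemma 3 and Theorem 5, applied to $W'$, give

$$\operatorname{sdim}M_{O(W')}(Y)=\dim L(W')_{x-x'}.$$

With (15), equation (16) becomes the equality of the coefficients of $T^x$ in (3). This proves (3).

**Inversion.** The system (3) is unitriangular and factors over the cosets of $\Gamma_0$. Hence its solution $\chi(W)$ factors too.

Let $W$ lie in one coset, and let $\tau\ge\sigma_W$. For large $N$, Henderson's theorem gives $O(W)\subset\overline{O(W_\tau)}$. Also $R(W_\tau)=R(W)$, since $R$ depends only on the sequence $b$. Semicontinuity and (11) now give $W_\tau\succeq W$. So the sum in (3) includes every double coset with nonzero Kazhdan–Lusztig polynomial.

Since $\sigma_{W'}$ is longest in its double coset, $P_{\tau,\sigma_{W'}}$ depends only on the double coset of $\tau$. Substituting (3) into the right side of (4) therefore gives

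$$\sum_{W'}\Big(\sum_\tau P^-_{\sigma_W,\tau}P_{\tau,\sigma_{W'}}(1)\Big)T^{x(W,W')}\chi(W')=\chi(W).\qquad∎$$

## 7. Two examples

Take $\Gamma=\mathbb C^\times$.

**Minimal models.** In the resonant case, let $W=[1]+[q_1^rq_2^s]$ with $0<r<d_1$ and $0<s<d_2$. Then $\mathfrak S$ is infinite dihedral, $\sigma_W=1$, and $P^-_{1,\tau}$ is the sign of $\tau$. Setting all $T_\gamma=T$ in (4) gives

$$\frac{1}{\prod_{j\ge1}(1-T^j)^2}\sum_{n\in\mathbb Z}\Big(T^{d_1d_2n^2+n(d_2r-d_1s)}-T^{(d_1n+r)(d_2n+s)}\Big).$$

For coprime $d_1,d_2$ this is a Virasoro minimal model character times a Heisenberg character, in agreement with [FFJMM].

For $(d_1,d_2,r,s)=(3,2,1,1)$ we have $q_3^2=q_1$, so $\partial_3W=\partial_1[q_3^{-1}]$. Thus $L(W)$ is a Fock module with the roles of $q_1$ and $q_3$ exchanged. Its character is $\prod_j(1-T^j)^{-1}$, and (4) reduces to Euler's pentagonal number theorem.

**Murnaghan-type modules.** Let $(q_1,q_2)=(t,q)$ be generic. Let $c_0\ge c_1\ge\cdots$ be the column lengths of a partition $\lambda$, extended by zeros. The MacMahon module $L(\psi)$ of generic level with one boundary partition $\lambda$ has one-dimensional weight spaces [FJMM1]. They are indexed by the finite order ideals of

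$$\{(j,m,i)\in\mathbb N^3:\ m\ge c_j\},$$

where the box $(j,m,i)$ has weight $q_1^jq_2^mq_3^i=t^{j-i}q^{m-i}$.

Let $\rho(z)=\prod_j(z-q_3q_1^{j-c_j})$, with the product over those $j$ for which $j=0$ or $c_j<c_{j-1}$. Replacing $\psi$ by $\rho\psi$ inserts $\prod_i\rho(z_i)$ into (5). Each $B_x$ has rank at most one, so this deletes exactly the weights that meet a zero of $\rho$. The surviving order ideals are those whose boxes all satisfy $i\le c_j$.

To such an ideal attach the tableau

$$\mathsf T(i,j)=c_j-i+\#\{m:(j,m,i)\text{ is in the ideal}\},\qquad 0\le i\le c_j.$$

This is a bijection onto the finitely supported reverse semistandard tableaux of shape $(\infty,\lambda)$. These index the Macdonald basis of the module $\widetilde W_\lambda$ of [BW]. The eigenvalue of the $n$-th Macdonald operator on that basis vector is

$$\sum_{(i,j)}\big(q^{n\mathsf T(i,j)}-1\big)t^{n(j-i)}=\text{const}+(q^n-1)\sum_{\gamma\in x}\gamma^n,$$

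where $x$ is the weight of the ideal. So $\widetilde W_\lambda$ has the normalized $q$-character of $L(\rho\psi)$, a shifted truncation of a MacMahon module. At the level of characters, this is the relation with [FJMM1] anticipated in [BW].

## References

[Ar] T. Arakawa, *Representation theory of W-algebras*, Invent. Math. 169 (2007).

[BFM] M. Bershtein, B. Feigin, G. Merzon, *Plane partitions with a "pit": generating functions and representation theory*, Selecta Math. 24 (2018).

[BW] M. Bechtloff Weising, *Murnaghan-type representations of the elliptic Hall algebra*, arXiv:2310.10249; full version arXiv:2405.00756.

[CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.

[FFJMM] B. Feigin, E. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *Quantum continuous $\mathfrak{gl}_\infty$: tensor products of Fock modules and $W_n$-characters*, Kyoto J. Math. 51 (2011).

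[FJMM1] B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *Quantum toroidal $\mathfrak{gl}_1$ algebra: plane partitions*, Kyoto J. Math. 52 (2012).

[FJMM2] B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *Finite type modules and Bethe ansatz for quantum toroidal $\mathfrak{gl}_1$*, arXiv:1603.02765.

[FM] M. Freitas, E. Mukhin, *Thin modules for quantum toroidal $\mathfrak{gl}_n$*, arXiv:2611.41233.

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[He] A. Henderson, *Nilpotent orbits of linear and cyclic quivers and Kazhdan–Lusztig polynomials of type A*, Represent. Theory 11 (2007); arXiv:math/0501054.

[KTWWY] J. Kamnitzer, P. Tingley, B. Webster, A. Weekes, O. Yacobi, *On category $\mathcal O$ for affine Grassmannian slices and categorified tensor products*, Proc. London Math. Soc. 119 (2019).

[Mi] K. Miki, *A $(q,\gamma)$ analog of the $W_{1+\infty}$ algebra*, J. Math. Phys. 48 (2007).

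[Na] H. Nakajima, *Quiver varieties and finite dimensional representations of quantum affine algebras*, J. Amer. Math. Soc. 14 (2001).

[Ne1] A. Neguţ, *Category $\mathcal O$ for quantum loop algebras*, arXiv:2501.00724.

[Ne2] A. Neguţ, *Quiver moduli and quantum loop algebras*, arXiv:2509.20815.

[NW] A. Neguţ, K. Wang, *Folding shuffle algebras and twisted $q$-characters*, arXiv:2606.02471.

[Va] E. Vasserot, *Induced and simple modules of double affine Hecke algebras*, Duke Math. J. 126 (2005).

[VV] M. Varagnolo, E. Vasserot, *Representations of shifted affine quantum groups and Coulomb branches*, arXiv:2503.06262.

[We] B. Webster, *Koszul duality between Higgs and Coulomb categories $\mathcal O$*, arXiv:1611.06541.
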